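\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newtheorem*{example}{Example}

\DeclareMathOperator{\Sg}{Sg}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\rk}{rk}
\newcommand{\algA}{{\mathbb A}}
\newcommand{\core}{{\mathbb A_0}}
\newcommand{\instI}{{\mathcal I}}
\newcommand{\instJ}{{\mathcal J}}

\title{A linear Helly theorem for tractable CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
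  A minimally unsatisfiable system of $2$-clauses, of Horn clauses or of linear equations
  on $n$ variables has $O(n)$ constraints.
  For clauses of length $k\geq 3$ the number can be of order $n^k$.
  Known results on non-redundancy and on few subpowers give a linear bound only for special classes of
  constraint languages.

  We prove the linear bound for every finite-domain language on the tractable side of the CSP dichotomy.
  The constant depends only on the size of the domain, and the constraints may have any arity.
  The bound follows from an analogue of Radon's theorem:
  if a finite algebra $\algA$ has a Siggers term, then, for a constant $c$, every set of $cn$ tuples in $\algA^n$
  has two disjoint subsets generating intersecting subalgebras.
  We deduce that the Helly number of the subalgebras of $\algA^n$ is $1$, $\Theta(n)$ or $2^{\Theta(n)}$,
  and that it is exponential exactly when $\algA$ has no Siggers term.
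  No complexity assumption is involved.
\end{abstract}

\section{Introduction}
  When an instance of the Constraint Satisfaction Problem (CSP) has no solution,
  a part of its constraints is usually enough to cause the conflict.
  This paper asks how large that part may have to be, in terms of the number $n$ of variables.
  Equivalently, it asks for the size of a \emph{critical} instance:
  an unsolvable instance which becomes solvable when any one constraint is deleted.

  In the classical tractable cases the answer is $O(n)$, each time for a different reason.
  An unsatisfiable $2$-CNF is refuted by two paths of implications,
  unit propagation refutes a Horn formula using one clause per variable and one more,
  and an inconsistent linear system has an inconsistent subsystem of at most $n+1$ equations.
  The classical hard problems behave differently.
  Toft~\cite{Toft} constructed $4$-critical graphs with quadratically many edges.
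  Lee~\cite{Lee}, answering a question of Rosenfeld, constructed critical $k$-CNFs with $\Omega(n^k)$ clauses for every $k\geq3$.

  The dichotomy theorem of Bulatov~\cite{Bulatov} and Zhuk~\cite{ZhukJACM} says which finite languages are tractable:
  the CSP is in P if the language has a Siggers polymorphism, and is NP-complete otherwise.
  It is natural to ask whether critical instances are of linear size throughout the tractable side.
  We have not found this question treated for general languages, but two lines of work give partial answers.

  The first one bounds \emph{irredundant} instances, in which no constraint follows from the others~\cite{BCK,BG}.
  Every critical instance is irredundant.
  By the results of Berman et al.~\cite{Few}, this gives $O(n)$ constraints for languages with a Mal'tsev polymorphism
  and $O(n^{k-1})$ for languages with a $k$-edge polymorphism.
  The approach cannot go much further, as irredundant instances can be of quadratic size for $2$-SAT
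  and of exponential size for Horn-SAT.

  The second one is algorithmic.
  Zhuk~\cite{ZhukUniversal} recently proved that every tractable language has polymorphisms with strong symmetries,
  called palette symmetries, and used them to round a singleton relaxation.
  Bodirsky~\cite{Bodirsky} turned them into an algorithm based on arc consistency and on intersections of $p$-groups.
  This algorithm deletes $O(n)$ values, and each deletion can be justified by $O(n)$ constraints.
  A quadratic bound can be extracted in this way, although we have not seen it stated.

  We answer the question positively.
  For every language with a Siggers polymorphism, finite or infinite, a critical instance has $O(n)$ constraints.
  The bound holds on every subset of the variables, so critical instances are sparse everywhere.
  Conversely, a language with no Siggers polymorphism pp-defines critical instances of exponential size.
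  Thus the border between P and NP-complete is also the border, unconditionally, between a linear and an exponential
  Helly number.

  Our proof derives Helly's property from Radon's, as in convex geometry.
  Its one deep ingredient is Zhuk's theorem on palette terms, which we use as a black box.
  We strengthen these terms with the dual Ramsey theorem, so that they ignore an argument block whose type has occurred before.
  We then use a linear dependence among tuples to order the blocks in such a way that every mismatch is ignored.
  Ramsey's theorem was used to obtain identities of finite algebras by Jovanovi\'c, Markovi\'c, McKenzie and Moore~\cite{JMMM}.
  The idea of comparing sets of values by their weight in a fractional solution comes from
  the work of Barto and Kozik on robust satisfiability~\cite{Robust}.

  Section~\ref{sect:notions} introduces the measures of size that we compare,
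  and Section~\ref{sect:main} states the main theorem and its consequences.
  Section~\ref{sect:algebra} collects algebraic notions and known results.
  Section~\ref{sect:words} sets up the language of words and events,
  which allows us to outline the proof in Section~\ref{sect:sketch}.
  The two main tools are developed in Sections~\ref{sect:trace} and~\ref{sect:balanced}.
  The upper bound is proved in Section~\ref{sect:upper} and the lower bound in Section~\ref{sect:lower}.
  In the appendix we obtain a nearly optimal constant for CSPs of bounded width.

\section{Notions of size for unsolvable instances}\label{sect:notions}
  A \emph{language} is a set $\Gamma$ of relations on a finite set $A$.
  An \emph{instance} over $\Gamma$ has finitely many variables and finitely many constraints $((x_1,\dotsc,x_k),R)$,
  with $k\geq1$ and $R\in\Gamma$.
  A \emph{solution} assigns elements of $A$ to the variables so that the scope $(x_1,\dotsc,x_k)$ of each constraint is sent into its relation.
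  We write $[n]$ for $\{1,\dotsc,n\}$.

  \subsection{Critical and irredundant instances}
    An instance is \emph{irredundant} if deleting any constraint enlarges the set of solutions.
    It is \emph{critical} if it is irredundant and has no solution.
    Every unsolvable instance contains a critical one.

    \begin{example}
      Take all the clauses $\neg x_{i_1}\vee\dotsb\vee\neg x_{i_k}$ with $1\leq i_1<\dotsb<i_k\leq n$.
      They form an irredundant Horn formula with $\binom nk$ clauses.
      On the other hand a critical Horn formula has at most $n+1$ clauses.
    \end{example}

  \subsection{The Helly number}
    An \emph{algebra} $\algA$ is a non-empty set $A$ with a family of operations of positive arity.
    All our algebras are finite.
    A \emph{subuniverse} of $\algA^n$ is a subset of $A^n$, possibly empty, closed under the operations applied coordinatewise.
    The smallest subuniverse containing a set $S$ is denoted by $\Sg(S)$.

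    A \emph{polymorphism} of $\Gamma$ is an operation on $A$ under which all the relations of $\Gamma$ are closed.
    If $\algA$ is the algebra of all the polymorphisms of $\Gamma$, then each constraint of an instance with $n$ variables
    defines a subuniverse of $\algA^n$.
    This leads to the following parameter.

    \begin{definition}
      The \emph{Helly number} $h_\algA(n)$ is the least $h$ such that every family of subuniverses of $\algA^n$ with empty intersection
      has a subfamily of at most $h$ members with empty intersection.
    \end{definition}
    \noindent In other words, $h_\algA(n)$ is the largest number of constraints in a critical instance with $n$ variables
    whose relations are subuniverses of powers of $\algA$.

    \begin{example}
      Let $\algA=(\{0,\dotsc,d-1\},\max)$ with $d\geq2$.
      List the conditions $x_i\geq j$, for $i\in[n]$ and $j\in[d-1]$, first by $j$ and then by $i$.
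      Require that the first condition holds, that each condition implies the next one, and that the last one fails.
      These constraints are closed under $\max$ and have no solution.
      Every initial segment of the list is the set of conditions satisfied by some tuple, so the instance is critical.
      Hence $h_\algA(n)\geq(d-1)n+1$.
    \end{example}

  \subsection{The Radon number}
    \begin{definition}
      The \emph{Radon number} $r_\algA(n)$ is the least $r$ such that every set of at least $r$ tuples in $A^n$
      has disjoint subsets $S,T$ with $\Sg(S)\cap\Sg(T)\neq\emptyset$.
    \end{definition}
    \noindent Note that $r_\algA(n)\leq|A|^n+1$.
    Both numbers are standard invariants of abstract convexity; see~\cite{Holmsen} for a survey.
    They are related by an inequality of Levi~\cite{Levi}.

    \begin{fact}\label{fact:levi}
      $h_\algA(n)<r_\algA(n)$.
    \end{fact}
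    \begin{proof}
      Let $R_1,\dotsc,R_m$ be a minimal family of subuniverses with empty intersection, and suppose that $m\geq r_\algA(n)$.
      Choose $a_i\in\bigcap_{j\neq i}R_j$.
      As $a_i\notin R_i$, these tuples are distinct.
      Take disjoint sets $S,T$ of them and a tuple $z\in\Sg(S)\cap\Sg(T)$.
      For each $j$ one of the sets $S,T$ omits $a_j$ and is therefore contained in $R_j$.
      So $z$ lies in every $R_j$, a contradiction.
    \end{proof}

\section{Critical instances and the main theorem}\label{sect:main}
  A \emph{Siggers operation} is a $4$-ary operation $s$ satisfying $s(x,y,z,x)=s(y,x,y,z)$ for all $x,y,z$.
  We do not require it to be idempotent.
  For $d\geq2$ put
  \[
    c_d=4d^{\lfloor d/2\rfloor+1}.
  \]
  We first state the result in terms of instances.

  \begin{corollary}\label{cor:critical}
    Let $\Gamma$ be a language on $d\geq2$ elements with a Siggers polymorphism.
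    In a critical instance over $\Gamma$, every set of $n$ variables contains the scopes of at most $c_dn$ constraints.
    In particular, every unsolvable instance with $n$ variables has an unsolvable subinstance with at most $c_dn$ constraints.
  \end{corollary}

  \subsection{The main theorem}
    \begin{theorem}\label{thm:main}
      Let $\algA$ be an algebra with $d\geq2$ elements.
      \begin{enumerate}
        \item If $\algA$ has a Siggers term operation, then $h_\algA(n)<r_\algA(n)\leq c_dn$ for every $n\geq1$.
        \item If $\algA$ has no Siggers term operation, then $h_\algA(n)\geq2^{n-d}$ for every $n>d$.
        \item If $\algA$ has a constant unary term operation, then $h_\algA(n)=1$. Otherwise $h_\algA(n)\geq n$ for every $n\geq2$.
      \end{enumerate}
      Consequently $h_\algA(n)$ is $1$, $\Theta(n)$ or $2^{\Theta(n)}$.
    \end{theorem}

    \begin{proof}[Proof of Corollary~\ref{cor:critical}]
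      Let $\algA$ be the algebra of polymorphisms of $\Gamma$, and let $Y$ be a set of $n\geq1$ variables of a critical instance.
      The constraints with scope inside $Y$ define subuniverses $R_1,\dotsc,R_m$ of $\algA^Y$.
      The solutions of the remaining constraints, projected to $Y$, form one more subuniverse $R_0$.
      We have $R_0\cap\dotsb\cap R_m=\emptyset$, and by criticality none of $R_1,\dotsc,R_m$ can be left out of this intersection.
      Therefore $m\leq h_\algA(n)<c_dn$.
    \end{proof}

    The order of growth in item~1 is optimal by item~3, but we do not determine the best constant.
    By the example in Section~\ref{sect:notions} it is at least $d-1$.
    For languages of bounded width the appendix matches this up to a factor of three.

  \subsection{Two further consequences}
    The lower bound has a version for finite languages.
    A relation is \emph{pp-definable} from $\Gamma$ if it can be defined from the relations of $\Gamma$ and equality
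    by conjunction and existential quantification.

    \begin{corollary}\label{cor:finite}
      Let $\Gamma$ be a language with no Siggers polymorphism, and let $k\geq3$.
      Some finite language pp-definable from $\Gamma$ has, for infinitely many $n$,
      critical instances with $n$ variables and $\Omega(n^k)$ constraints.
    \end{corollary}
    \noindent The proof is in Section~\ref{sect:lower}.
    Passing to pp-definable relations cannot be avoided.
    Positive $1$-in-$3$-SAT is NP-complete, but its constraints are linear equations over $\mathbb Q$,
    so its irredundant instances have at most $n+1$ constraints.

    The second consequence concerns search with a separation oracle.
    Suppose that $R$ is an unknown subuniverse of $\algA^n$.
    Given a tuple $a$, the oracle either confirms that $a\in R$ or returns a subuniverse which contains $R$ and omits $a$.
    The task is to find an element of $R$ or to conclude that $R$ is empty.
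    We count only the queries.

    \begin{corollary}\label{cor:oracle}
      If $\algA$ has a Siggers term operation, then $O(n^2)$ queries suffice.
      Otherwise every deterministic strategy needs $2^{\Omega(n)}$ queries.
    \end{corollary}
    \begin{proof}
      Put $h=h_\algA(n)$.
      We use the classical centerpoint method.
      Let $Y\neq\emptyset$ be the intersection of the subuniverses returned so far; initially $Y=A^n$.
      Consider the subuniverses which omit fewer than $|Y|/h$ elements of $Y$.
      Any $h$ of them intersect, so all of them share a tuple $a$.
      Query $a$.
      If $a\notin R$, the returned subuniverse omits at least $|Y|/h$ elements of $Y$.
      After more than $hn\ln|A|$ such answers $Y$ is empty, and so is $R$.

      For the lower bound take a minimal family of $h$ subuniverses with empty intersection,
      and answer each query with a member which omits it.
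      After fewer than $h$ queries the returned sets have a non-empty intersection,
      and $R$ can still be either this intersection or the empty set.
      Both bounds now follow from Theorem~\ref{thm:main}.
    \end{proof}

\section{Algebraic notions and tools}\label{sect:algebra}
  \subsection{Cores and basic reductions}\label{sect:core}
    An operation $f$ is \emph{idempotent} if $f(x,\dotsc,x)=x$ for all $x$, and an algebra is idempotent if all its operations are.
    We recall the standard reduction to idempotent algebras~\cite{BJK}.

    Choose a unary term operation $e$ of $\algA$ whose image $A_0$ is as small as possible.
    Replacing $e$ by one of its powers, we may assume that $e$ is the identity on $A_0$.
    The \emph{core} $\core$ is the algebra on $A_0$ whose operations are all the idempotent operations of the form
    $(e\circ t)|_{A_0}$, where $t$ is a term operation of $\algA$.

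    \begin{fact}\label{fact:core}
      The following hold.
      \begin{enumerate}
        \item For every unary term operation $u$, the map $e\circ u$ permutes $A_0$.
          The inverse permutation is the restriction of a unary term operation.
        \item $\algA$ has a Siggers term operation if and only if $\core$ has one.
        \item $r_\algA(n)\leq r_\core(n)$.
      \end{enumerate}
    \end{fact}
    \begin{proof}
      The image of $e\circ u\circ e$ lies in $A_0$ and cannot be smaller than $A_0$.
      So $e\circ u$ permutes $A_0$, and its inverse is one of its powers.

      If $s$ is a Siggers term operation of $\algA$, let $v$ be a unary term operation inverting $x\mapsto e(s(x,x,x,x))$ on $A_0$.
      Then $v\circ e\circ s$ restricts to a Siggers operation of $\core$.
      Conversely, every term operation of $\core$ has the form $(e\circ t)|_{A_0}$.
      If it is a Siggers operation, so is $e(t(e(x_1),\dotsc,e(x_4)))$.

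      For item~3 let $X\subseteq A^n$ have at least $r_\core(n)$ elements.
      If $e(x)=e(y)$ for distinct $x,y\in X$, take $S=\{x\}$ and $T=\{y\}$.
      Otherwise $|e(X)|=|X|$, and there are disjoint $S,T\subseteq X$ such that $e(S)$ and $e(T)$
      generate intersecting subuniverses of $\core^n$.
      These subuniverses are contained in those generated by $S$ and $T$ in $\algA^n$.
    \end{proof}

    \begin{proof}[Proof of item 3 of Theorem~\ref{thm:main}]
      If $\algA$ has a constant unary term operation, then all the non-empty subuniverses of $\algA^n$ share a constant tuple.
      Otherwise $A_0$ contains two distinct elements $b,b'$.
      By Fact~\ref{fact:core} the relation $N=\Sg(\{(b,b')\})$ contains no pair of the form $(a,a)$.
      The $n$ constraints $x_1=x_2,\dotsc,x_{n-1}=x_n$ and $(x_1,x_n)\in N$ form a critical instance.
    \end{proof}

  \subsection{Known results}
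    The first result combines theorems of Bulatov and Jeavons~\cite{BJ}, Siggers~\cite{Siggers},
    and Kearnes, Markovi\'c and McKenzie~\cite{KMM}.

    \begin{theorem}\label{thm:projections}
      A finite idempotent algebra with no Siggers term operation has a subalgebra which maps homomorphically onto
      a two-element algebra all of whose operations are projections.
    \end{theorem}

    A surjection $\sigma\colon[M]\to[j]$ is \emph{rigid} if $\min\sigma^{-1}(1)<\dotsb<\min\sigma^{-1}(j)$.
    A composition of rigid surjections is rigid.
    The dual Ramsey theorem of Graham and Rothschild~\cite{GR} reads as follows.

    \begin{theorem}\label{thm:ramsey}
      For all $1\leq j\leq m$ and $c\geq1$ there is $M\geq m$ with the following property.
      For every colouring of the rigid surjections $[M]\to[j]$ with $c$ colours there is a rigid surjection $\pi\colon[M]\to[m]$
      such that all the maps $\sigma\circ\pi$, for rigid surjections $\sigma\colon[m]\to[j]$, have the same colour.
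    \end{theorem}

    Next we need the base packing form of the matroid union theorem, due to Edmonds and Nash-Williams;
    see~\cite[Chapter~42]{Schrijver}.

    \begin{theorem}\label{thm:packing}
      Matroids on a finite set $X$, with rank functions $\rk_1,\dotsc,\rk_t$, have pairwise disjoint bases, one for each matroid, if and only if
      \[
        |X\setminus Y|\geq\sum_{i=1}^t\big(\rk_i(X)-\rk_i(Y)\big)\qquad\text{for every }Y\subseteq X.
      \]
    \end{theorem}

    Finally we use Burnside's basis theorem.
    If $H$ is a finite $p$-group with Frattini subgroup $\Phi(H)$, then $H/\Phi(H)$ is a vector space over $\mathbb F_p$,
    and a subset of $H$ generates $H$ if and only if its image spans this space.

\section{Words and events}\label{sect:words}
  In Sections~\ref{sect:words}--\ref{sect:upper} the algebra $\algA$ is idempotent, has $d\geq2$ elements and has a Siggers term operation.
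  We put $\rho=\lfloor d/2\rfloor$, and $p$ ranges over the primes not greater than $d$.

  \subsection{Counting subwords}
    For words $U,W$ over $A$ let $\binom UW$ be the number of occurrences of $W$ in $U$ as a subsequence.
    Write $U\equiv V$ if $\binom UW$ and $\binom VW$ are congruent modulo every $p$, for every $W$ of length at most $\rho$.
    Equivalences of this kind go back to Th\'erien~\cite{Therien}.
    Their use for CSPs is due to Barto, Kompatscher and Zhuk; see~\cite{ZhukUniversal,Bodirsky}.

    Consider the ring of polynomials over $\mathbb F_p$ in non-commuting indeterminates $\xi_a$, $a\in A$,
    in which the monomials of degree greater than $\rho$ are set to zero.
    Its elements with constant term $1$ form a multiplicative group $G_p$, and
    \begin{equation}\label{eq:order}
      \log_p|G_p|=d+d^2+\dotsb+d^\rho\leq2d^\rho.
    \end{equation}
    For a word $U=u_1\dotsm u_l$ put $\gamma_p(U)=(1+\xi_{u_1})\dotsm(1+\xi_{u_l})$.
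    The coefficients of $\gamma_p(U)$ are the numbers $\binom UW$ modulo $p$.
    The maps $\gamma_p$ combine to a monoid homomorphism $\gamma$ into $G=\prod_pG_p$,
    and $U\equiv V$ if and only if $\gamma(U)=\gamma(V)$.

    Let $q_p$ be the least power of $p$ greater than $\rho$, and let $Q=\prod_pq_p$.
    Every $p$ divides $Q$.
    For $B\subseteq A$ we write $U|_B$ for the word obtained from $U$ by erasing the letters outside $B$.

    \begin{fact}\label{fact:words}
      Let $U,V$ be words over $A$.
      \begin{enumerate}
        \item $U^Q$ is equivalent to the empty word.
        \item If $U\equiv V$, then the lengths of $U$ and $V$ are congruent modulo $Q$.
        \item If $U\equiv V$ and $B\subseteq A$, then $U|_B\equiv V|_B$.
      \end{enumerate}
    \end{fact}
    \begin{proof}
      If $\eta$ has constant term $0$, then $(1+\eta)^{q_p}=1+\eta^{q_p}=1$, which gives item~1.
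      Substituting a single indeterminate $\xi$ for all the $\xi_a$ turns $\gamma_p(U)$ into $(1+\xi)^{|U|}$.
      Since $q_p/p\leq\rho$, the order of $1+\xi$ is exactly $q_p$, which gives item~2.
      For item~3 substitute $0$ for $\xi_a$ whenever $a\notin B$.
    \end{proof}

  \subsection{Blocks and palettes}
    Let $k>1$ be congruent to $1$ modulo $Q$.
    A \emph{block} is a word of length $k$ over $A$.
    Its \emph{content} is the set of its letters, and its \emph{type} is the pair formed by its content and its image under $\gamma$.
    A sequence of blocks is a \emph{palette} if, for every letter $a$ occurring in it, one of the blocks is $a^k$.
    This property depends only on the set of types in the sequence, so we also speak of palettes of types.

    The following is Corollary~5.32 of Zhuk~\cite{ZhukUniversal}, in the formulation of~\cite[Theorem~3.2]{Bodirsky}.
    There $k-1$ only needs to be a positive multiple of the product of the primes not greater than $d$.

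    \begin{theorem}\label{thm:palette}
      For every $m\geq1$ and every $k$ as above, $\algA$ has a term operation $f$ of arity $mk$ such that
      \[
        f(U_1,\dotsc,U_m)=f(V_1,\dotsc,V_m)
      \]
      whenever both sequences of blocks are palettes and, for each $l$, the blocks $U_l$ and $V_l$ have the same type.
    \end{theorem}

  \subsection{Words of tuples}
    Let $X\subseteq A^n$.
    A word $W$ over $X$ has $n$ \emph{columns}: $W[i]$ is the word over $A$ formed by the $i$-th coordinates of the letters of $W$.
    Put
    \[
      H(X)=\big\{(\gamma(W[1]),\dotsc,\gamma(W[n])):W\text{ is a word over }X\big\}.
    \]
    This is a submonoid of the finite group $G^n$ and hence a subgroup.
    Its projection to $G_p^n$ is denoted by $H_p(X)$ and is generated by the images of the tuples in $X$.
    The groups $G_p^n$ have pairwise coprime orders, so $H(X)=\prod_pH_p(X)$.

  \subsection{Balanced sets and events}\label{sect:events}
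    For $x\in A^n$ let $\chi(x)\in\mathbb R^{[n]\times A}$ be the vector with entry $1$ at $(i,a)$ if $x_i=a$, and $0$ otherwise.
    We write $\dim(X)$ for the dimension of the linear span of $\chi(X)$.
    The entries of $\chi(x)$ have the same sum for every $i$, so $\dim(X)\leq(d-1)n+1$.

    \begin{definition}
      Non-empty sets $S,T\subseteq A^n$ are \emph{balanced} if there are positive weights $w_S\colon S\to\mathbb R$ and $w_T\colon T\to\mathbb R$ such that
      \[
        \sum_{s\in S}w_S(s)\chi(s)=\sum_{t\in T}w_T(t)\chi(t).
      \]
    \end{definition}
    Fix such sets and weights.
    For each $i$ the projections $\proj_iS$ and $\proj_iT$ coincide; we denote this set by $D_i$.
    An \emph{event} is a pair $E=(i,B)$ with $\emptyset\neq B\subseteq D_i$.
    For $Z\in\{S,T\}$ we put $Z_E=\{z\in Z:z_i\in B\}$, which is a non-empty set.
    The sets $S_E$ and $T_E$ have the same total weight.
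    We call it the \emph{weight} of $E$ and denote it by $\nu(E)$.

    \begin{fact}\label{fact:monotone}
      Let $Z\in\{S,T\}$, let $E$ be an event, let $j\in[n]$ and put $F=(j,\proj_jZ_E)$.
      Then $\nu(F)\geq\nu(E)$, with equality if and only if $Z_F=Z_E$.
    \end{fact}
    \begin{proof}
      We have $Z_E\subseteq Z_F$, and all the weights are positive.
    \end{proof}

\section{The idempotent case and outline of the proof}\label{sect:sketch}
  By Facts~\ref{fact:levi} and~\ref{fact:core}, item~1 of Theorem~\ref{thm:main} reduces to the following statement.
  Indeed $c_d$ increases with $d$, and a one-element core has Radon number $2$.

  \begin{theorem}\label{thm:idempotent}
    Let $\algA$ be an idempotent algebra with $d\geq2$ elements and a Siggers term operation.
    Every set of at least $c_dn$ tuples in $A^n$ has disjoint subsets $S,T$ with $\Sg(S)\cap\Sg(T)\neq\emptyset$.
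  \end{theorem}

  \subsection{Choosing the two sets}
    We look for disjoint sets $S,T$ which are balanced and satisfy $H(S)=H(T)$.
    The first condition concerns a vector space of dimension $O(n)$.
    The second concerns a group of order $2^{O(n)}$.
    Matroid packing shows that $O(n)$ tuples are enough to meet both.
    This is done in Section~\ref{sect:upper}.

  \subsection{Finding a common tuple}
    We then want to apply one term to words over $S$ and to words over $T$, and to obtain the same tuple.
    Theorem~\ref{thm:palette} would require the words to have columns of equal types, pair by pair and in every coordinate.
    This is too much to ask, even of quadratically many tuples.

    \begin{example}
      Take the characteristic vectors in $\{0,1\}^n$ of the $n(n-1)/6$ triples of a Steiner triple system,
      and let $S,T$ be disjoint sets of them.
      The palette condition calls for a word $U$ over $S$ with $U[i]=1^k$ for some $i$.
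      The matching word $V$ over $T$ must have $V[i]=1^k$ as well.
      The letter $1$ occurs in some other column $U[j]$.
      It cannot occur in $V[j]$, because only one triple contains both $i$ and $j$.
    \end{example}

    We therefore allow the types to differ, and make the differences harmless.
    In Section~\ref{sect:trace} we construct a term for which only the first occurrence of each type matters.
    In Section~\ref{sect:balanced} we build words over $S_E$ and $T_E$ for every event $E$, and list the heavier events first.
    In a given coordinate either the two columns have the same type,
    or both their types have already been supplied by heavier events.

\section{Tools: terms which ignore repeated types}\label{sect:trace}
  The \emph{trace} of a sequence of blocks is the list of the distinct types in the sequence, in the order of their first occurrences.

  \begin{proposition}\label{prop:trace}
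    Let $m\geq1$, and let $k>1$ be congruent to $1$ modulo $Q$.
    Then $\algA$ has a term operation $g$ of arity $mk$ such that
    \[
      g(U_1,\dotsc,U_m)=g(V_1,\dotsc,V_m)
    \]
    whenever the two sequences of blocks are palettes with the same trace.
  \end{proposition}
  \begin{proof}
    Let $\Theta$ be the finite set of types of blocks of length $k$, and put $c=d^{|\Theta|^m}$.
    Let $M_0=m$.
    For $j=1,\dotsc,m$ let $M_j$ be given by Theorem~\ref{thm:ramsey} for the parameters $j$, $M_{j-1}$ and $c$.
    Put $M=M_m$, and let $f$ be given by Theorem~\ref{thm:palette} for $M$ blocks of length $k$.
    The value of $f$ on a palette depends only on the types, so $f$ induces a map $\bar f$ from the palettes in $\Theta^M$ to $A$.

    For $j\leq m$, we colour a rigid surjection $\sigma\colon[M]\to[j]$ by the function
    \[
      \kappa(\sigma)\colon(\theta_1,\dotsc,\theta_j)\mapsto\bar f(\theta_{\sigma(1)},\dotsc,\theta_{\sigma(M)}),
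    \]
    defined on the palettes in $\Theta^j$.
    It is well defined because $\sigma$ is onto.
    For each $j$ there are at most $c$ colours.

    We choose rigid surjections $\pi_j\colon[M_j]\to[M_{j-1}]$ for $j=m,m-1,\dotsc,1$ in turn.
    To choose $\pi_j$, colour each rigid surjection $\sigma\colon[M_j]\to[j]$ by
    $\kappa(\sigma\circ\pi_{j+1}\circ\dotsb\circ\pi_m)$ and apply Theorem~\ref{thm:ramsey}.
    Let $\pi=\pi_1\circ\dotsb\circ\pi_m\colon[M]\to[m]$.
    If $\sigma\colon[m]\to[j]$ is rigid, then so is $\sigma\circ\pi_1\circ\dotsb\circ\pi_{j-1}\colon[M_{j-1}]\to[j]$.
    By the choice of $\pi_j$, the colour $\kappa(\sigma\circ\pi)$ therefore depends only on $j$.
    Denote it by $\kappa_j$.

    Define $g(U_1,\dotsc,U_m)=f(U_{\pi(1)},\dotsc,U_{\pi(M)})$.
    Let $(U_1,\dotsc,U_m)$ be a palette with trace $(\theta_1,\dotsc,\theta_j)$.
    There is a rigid surjection $\sigma\colon[m]\to[j]$ such that each $U_l$ has type $\theta_{\sigma(l)}$.
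    Then
    \[
      g(U_1,\dotsc,U_m)=\kappa(\sigma\circ\pi)(\theta_1,\dotsc,\theta_j)=\kappa_j(\theta_1,\dotsc,\theta_j),
    \]
    and the right-hand side depends only on the trace.
  \end{proof}

\section{Tools: balanced sets generating the same group}\label{sect:balanced}
  This section gives a sufficient condition for two subuniverses to intersect.
  The condition refers only to their generators and to the size of the domain.

  \begin{theorem}\label{thm:meet}
    If $S,T\subseteq A^n$ are balanced and $H(S)=H(T)$, then $\Sg(S)\cap\Sg(T)\neq\emptyset$.
  \end{theorem}

  We fix weights as in Section~\ref{sect:events}.
  Since $H(S)=H(T)$, for every $s\in S$ there is a word $\tau(s)$ over $T$ such that
  \begin{equation}\label{eq:tau}
    \tau(s)[j]\equiv s_j\qquad\text{for every }j\in[n],
  \end{equation}
  where $s_j$ is read as a one-letter word.
  The same holds with the roles of $S$ and $T$ exchanged.

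  \begin{claim}\label{claim:same}
    For events $E,F$ we have $S_E=S_F$ if and only if $T_E=T_F$.
  \end{claim}
  \begin{proof}
    By symmetry we may assume $T_E=T_F$ and prove $S_E=S_F$.
    Let $E=(i,B)$ and $s\in S$.
    The number of letters of $\tau(s)$ which lie in $T_E$ is the length of $\tau(s)[i]|_B$.
    By~\eqref{eq:tau} and Fact~\ref{fact:words}, this number is congruent modulo $Q$ to $1$ if $s\in S_E$, and to $0$ otherwise.
    The same is true for $F$.
    As $T_E=T_F$ and $Q\geq2$, we have $s\in S_E$ exactly when $s\in S_F$.
  \end{proof}

  We say that a coordinate $j$ \emph{determines} an event $E$ if $S_E=S_{(j,C)}$ for some event $(j,C)$.
  In this case also $T_E=T_{(j,C)}$, and
  \begin{equation}\label{eq:content}
    \proj_jS_E=C=\proj_jT_E.
  \end{equation}
  The coordinate $i$ determines every event $(i,B)$.

  \begin{claim}\label{claim:erase}
    Let $E$ be an event and $s\in S_E$.
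    There is a word $\tau_E(s)$ over $T_E$ such that $\tau_E(s)[j]\equiv s_j$ for every coordinate $j$ which determines $E$.
  \end{claim}
  \begin{proof}
    Obtain $\tau_E(s)$ by erasing from $\tau(s)$ the letters outside $T_E$.
    Suppose that $S_E=S_{(j,C)}$.
    Then $T_E=T_{(j,C)}$, so $\tau_E(s)[j]=\tau(s)[j]|_C$.
    As $s_j\in C$, this word is equivalent to $s_j$ by~\eqref{eq:tau} and item~3 of Fact~\ref{fact:words}.
  \end{proof}

  Next we construct the words to which the term will be applied.

  \begin{claim}\label{claim:lists}
    There are an integer $k>1$ congruent to $1$ modulo $Q$ and, for every event $E=(i,B)$,
    a finite list $L_E$ of pairs $(U,V)$ of words of length $k$, such that:
    \begin{enumerate}
      \item the set of letters of $U$ is $S_E$, and the set of letters of $V$ is $T_E$;
      \item if $j$ determines $E$, then $U[j]$ and $V[j]$ have the same type;
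      \item for every block of length $k$ with content $B$, there is a pair $(U,V)$ in $L_E$
        such that $U[i]$ and $V[i]$ both have the type of this block.
    \end{enumerate}
  \end{claim}
  \begin{proof}
    Fix $E=(i,B)$.
    The words over $B$ of length congruent to $1$ modulo $Q$ fall into finitely many classes of $\equiv$.
    Choose a representative $W$ of each class.
    Since $B=\proj_iS_E$, there is a word $U$ over $S_E$ with $U[i]=W$.
    Let $V$ be obtained from $U$ by replacing each letter $s$ by $\tau_E(s)$.
    By Claim~\ref{claim:erase}, $U[j]\equiv V[j]$ for every $j$ which determines $E$.
    Taking $j=i$ and using item~2 of Fact~\ref{fact:words}, we see that both words have length congruent to $1$ modulo $Q$.

    Append $s^Q$ to $U$ for every $s\in S_E$, and append $t^Q$ to $V$ for every $t\in T_E$.
    Having done this for all the events and all the representatives, we have finitely many words.
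    Choose $k$ congruent to $1$ modulo $Q$ and greater than all their lengths.
    Bring each word to length $k$ by appending $Q$-th powers of one of its own letters.
    By item~1 of Fact~\ref{fact:words}, none of these additions changes the $\equiv$-class of a column.

    Let $L_E$ consist of the pairs obtained for $E$.
    Item~1 holds by construction.
    For item~2, the columns $U[j]$ and $V[j]$ are equivalent, and they have the same content by item~1 and~\eqref{eq:content}.
    For item~3, a block of length $k$ with content $B$ is equivalent to some representative $W$.
    In the pair built from $W$, both $i$-th columns are equivalent to $W$ and have content $B$.
  \end{proof}

  Order the events by non-increasing weight, breaking ties arbitrarily.
  Concatenate the lists $L_E$ in this order, and call the result $(U_1,V_1),\dotsc,(U_m,V_m)$.

  \begin{claim}\label{claim:trace}
    For every $j\in[n]$, the sequences $(U_1[j],\dotsc,U_m[j])$ and $(V_1[j],\dotsc,V_m[j])$ are palettes with the same trace.
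  \end{claim}
  \begin{proof}
    Every letter $a$ occurring in these sequences belongs to $D_j$.
    The list of the event $(j,\{a\})$ puts the block $a^k$ into both sequences, so they are palettes.

    We show by induction on $l$ that their initial segments of length $l$ have the same trace.
    Let $(U_l,V_l)$ come from $L_E$.
    If $j$ determines $E$, then $U_l[j]$ and $V_l[j]$ have the same type, and the two traces change in the same way.

    Suppose that $j$ does not determine $E$.
    The content of $U_l[j]$ is $C=\proj_jS_E$.
    We have $S_{(j,C)}\neq S_E$, so $\nu(j,C)>\nu(E)$ by Fact~\ref{fact:monotone}.
    Hence the whole list $L_{(j,C)}$ precedes $L_E$.
    By item~3 of Claim~\ref{claim:lists}, the type of $U_l[j]$ occurs among $U_1[j],\dotsc,U_{l-1}[j]$.

    Similarly, the content of $V_l[j]$ is $C'=\proj_jT_E$.
    By Claim~\ref{claim:same} we have $T_{(j,C')}\neq T_E$, so $\nu(j,C')>\nu(E)$.
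    Thus the type of $V_l[j]$ occurs among $V_1[j],\dotsc,V_{l-1}[j]$.
    Neither trace changes, and the inductive step is complete.
  \end{proof}

  Let $g$ be given by Proposition~\ref{prop:trace} for these $m$ and $k$.
  Applying $g$ coordinatewise to the $mk$ tuples of $U_1\dotsm U_m$ gives an element of $\Sg(S)$.
  Applying it to the tuples of $V_1\dotsm V_m$ gives an element of $\Sg(T)$.
  By Claim~\ref{claim:trace} the two elements agree in every coordinate.
  This proves Theorem~\ref{thm:meet}.

\section{The algebra has a Siggers term}\label{sect:upper}
  We now prove Theorem~\ref{thm:idempotent}.
  Let $X_0\subseteq A^n$ have at least $c_dn$ elements.
  By Theorem~\ref{thm:meet} it suffices to find disjoint balanced sets $S,T\subseteq X_0$ with $H(S)=H(T)$.

  \subsection{Some subset has many disjoint bases}
    For $Y\subseteq X_0$ put
    \[
      \varphi(Y)=\dim(Y)+2\sum_p\log_p|H_p(Y)|.
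    \]
    There are at most $d-1$ primes $p$, so~\eqref{eq:order} gives
    \[
      \varphi(X_0)\leq dn+4(d-1)d^\rho n<4d^{\rho+1}n=c_dn.
    \]
    Choose $X\subseteq X_0$ maximizing $|X|-\varphi(X)$.
    The maximum is positive and $\varphi(\emptyset)=0$, so $X$ is non-empty.
    By maximality,
    \begin{equation}\label{eq:dense}
      |X\setminus Y|\geq\varphi(X)-\varphi(Y)\qquad\text{for every }Y\subseteq X.
    \end{equation}

    \begin{claim}\label{claim:bases}
      There are pairwise disjoint non-empty sets $S_0,T_0,Z\subseteq X$ such that
      $H(S_0)=H(T_0)=H(X)$ and $\dim(Z)=\dim(X)$.
    \end{claim}
    \begin{proof}
      Let $\mathcal M_0$ be the matroid on $X$ with rank function $\dim$.
      For each $p$ let $\Phi_p$ be the Frattini subgroup of $H_p(X)$.
      Let $\mathcal M_p$ be the linear matroid on $X$ given by the images of the tuples in the vector space $H_p(X)/\Phi_p$.
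      Its rank function satisfies
      \[
        \rk_p(X)-\rk_p(Y)=\log_p[H_p(X):H_p(Y)\Phi_p]\leq\log_p|H_p(X)|-\log_p|H_p(Y)|.
      \]
      By~\eqref{eq:dense}, Theorem~\ref{thm:packing} applies to one copy of $\mathcal M_0$ together with two copies of each $\mathcal M_p$.
      Take pairwise disjoint bases of these matroids.
      Let $Z$ be the basis of $\mathcal M_0$.
      For each $p$, put one basis of $\mathcal M_p$ into $S_0$ and the other into $T_0$.

      By Burnside's basis theorem $H_p(S_0)=H_p(T_0)=H_p(X)$ for every $p$, and hence $H(S_0)=H(T_0)=H(X)$.
      The three sets are non-empty because $\dim(X)>0$ and $H(X)$ is non-trivial.
    \end{proof}

  \subsection{The two sets can be balanced}\label{sect:balancing}
    It remains to split $Z$ by signs, as in the proof of Radon's theorem.
    The vectors $\chi(z)$, for $z\in Z$, span all of $\chi(X)$.
    So there are real numbers $\lambda_z$ such that
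    \[
      \sum_{s\in S_0}\chi(s)-\sum_{t\in T_0}\chi(t)=\sum_{z\in Z}\lambda_z\chi(z).
    \]
    Put
    \[
      S=S_0\cup\{z\in Z:\lambda_z<0\},\qquad T=T_0\cup\{z\in Z:\lambda_z>0\}.
    \]
    These sets are disjoint.
    Giving weight $1$ to the elements of $S_0\cup T_0$ and weight $|\lambda_z|$ to each added element $z$ shows that they are balanced.
    Since $S_0\subseteq S\subseteq X$ and $T_0\subseteq T\subseteq X$, we have $H(S)=H(X)=H(T)$.
    This completes the proof of Theorem~\ref{thm:idempotent}, and with it of item~1 of Theorem~\ref{thm:main}.

\section{The algebra has no Siggers term}\label{sect:lower}
  Now let $\algA$ be an algebra with $d$ elements and no Siggers term operation; it need not be idempotent.
  We use the standard encoding of Boolean relations~\cite{BJK}, in a form which keeps the number of constraints unchanged.

  Let $e$ and $\core$ be as in Section~\ref{sect:core}, and write $A_0=\{b_1,\dotsc,b_\beta\}$.
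  By Fact~\ref{fact:core} and Theorem~\ref{thm:projections} there are a subuniverse $K$ of $\core$ and a surjection $\psi\colon K\to\{0,1\}$
  with the following property.
  For every operation $f$ of $\core$ there is an index $i$ such that $\psi(f(x_1,\dotsc,x_l))=\psi(x_i)$ for all $x_1,\dotsc,x_l\in K$.
  Choose $a_0,a_1\in K$ with $\psi(a_0)=0$ and $\psi(a_1)=1$.

  For a non-empty relation $R\subseteq\{0,1\}^k$ define a subuniverse of $\algA^{k+\beta}$ by
  \[
    R^\sharp=\Sg\big(\{(a_{u_1},\dotsc,a_{u_k},b_1,\dotsc,b_\beta):u\in R\}\big).
  \]
  Let $\instJ$ be a Boolean instance with non-empty relations.
  We form $\instJ^\sharp$ by adding variables $y_1,\dotsc,y_\beta$, common to all the constraints,
  and replacing each constraint $((x_1,\dotsc,x_k),R)$ by $((x_1,\dotsc,x_k,y_1,\dotsc,y_\beta),R^\sharp)$.

  \begin{claim}\label{claim:encoding}
    $\instJ$ has a solution if and only if $\instJ^\sharp$ has one.
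  \end{claim}
  \begin{proof}
    A solution $u$ of $\instJ$ gives the solution $x\mapsto a_{u(x)}$, $y_i\mapsto b_i$ of $\instJ^\sharp$.

    Conversely, let $z$ be a solution of $\instJ^\sharp$.
    We may assume that there is at least one constraint.
    For each constraint, the values of $z$ on its scope are obtained by applying some term operation $t$ to the generators of its relation $R^\sharp$.
    In particular $z(y_i)=t(b_i,\dotsc,b_i)$.
    By Fact~\ref{fact:core}, the map $b_i\mapsto e(z(y_i))$ is a permutation of $A_0$,
    and its inverse is the restriction of a unary term operation $v$.
    This permutation does not depend on the constraint, so one $v$ serves for all of them.

    For each constraint, $v\circ e\circ t$ restricts to an idempotent operation on $A_0$, which is an operation of $\core$.
    It preserves $K$ and acts as a projection modulo $\psi$.
    Hence $x\mapsto\psi(v(e(z(x))))$ is defined on the variables $x_1,\dotsc,x_k$ of the constraint, and sends them to a tuple of $R$.
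    This map therefore satisfies every constraint of $\instJ$.
  \end{proof}

  The claim applies to every subinstance of $\instJ$, so $\instJ^\sharp$ is critical whenever $\instJ$ is.
  Let $n>d$, and let $\instJ$ consist of all the $2^{n-\beta}$ clauses which use each of $n-\beta$ variables exactly once.
  Every assignment violates exactly one of these clauses, so $\instJ$ is critical.
  The instance $\instJ^\sharp$ has $n$ variables, and therefore $h_\algA(n)\geq2^{n-\beta}\geq2^{n-d}$.
  This proves item~2 and completes the proof of Theorem~\ref{thm:main}.

  \begin{proof}[Proof of Corollary~\ref{cor:finite}]
    Let $\algA$ be the algebra of polymorphisms of $\Gamma$.
    The non-empty subuniverses of finite powers of $\algA$ are pp-definable from $\Gamma$~\cite{Geiger}.
    Take the finite language consisting of the relations $R^\sharp$, where $R$ is defined by a clause of length $k$.
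    Apply the construction above to the critical $k$-CNFs with $\Omega(n^k)$ clauses from~\cite{Lee}.
  \end{proof}

\appendix

\section{A better constant for bounded width}
  A finite language has bounded width if and only if the core of its algebra of polymorphisms
  generates a congruence meet-semidistributive variety~\cite{LZ,BW}.
  For such algebras the groups are not needed, and neither is Theorem~\ref{thm:palette}.

  \begin{theorem}\label{thm:width}
    Let $\algA$ be an algebra with $d\geq2$ elements whose core generates a congruence meet-semidistributive variety.
    Then $r_\algA(n)\leq3(d-1)n+4$.
    In particular, a critical instance with $n$ variables over a language of bounded width on $d$ elements has at most $3(d-1)n+3$ constraints.
  \end{theorem}

  We use Kozik's notion of $pq$-consistency.
  Consider an instance in which every variable $x$ has a non-empty domain $A_x$.
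  It is \emph{arc consistent} if every constraint projects onto the domain of each of its variables.
  A \emph{step} is a constraint together with two positions of its scope.
  It leads from the variable in the first position to the variable in the second,
  and defines a binary relation, namely the projection of the constraint to these positions.
  A \emph{path} is a sequence of consecutive steps, and it defines the composition of their relations.
  In this appendix $p$ and $q$ denote paths, $p+q$ is their concatenation, and $lp$ is the concatenation of $l$ copies of $p$.

  \begin{theorem}[{\cite[Appendix~A]{Kozik}}]\label{thm:pq}
    Let $\algA$ be a finite idempotent algebra generating a congruence meet-semidistributive variety.
    Let $\instI$ be an arc consistent instance whose domains and relations are subuniverses of powers of $\algA$.
    Suppose that for every variable $x$, every $a\in A_x$ and all paths $p,q$ from $x$ to $x$
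    there is $l$ such that $(a,a)$ belongs to the relation defined by $l(p+q)+p$.
    Then $\instI$ has a solution.
  \end{theorem}

  \subsection{Choosing the two sets (analogue of Section~\ref{sect:upper})}
    By Fact~\ref{fact:core} we may assume that $\algA$ is idempotent and generates a congruence meet-semidistributive variety.
    Let $X_0\subseteq A^n$ have at least $3(d-1)n+4$ elements, so that $|X_0|>3\dim(X_0)$.
    Choose $X\subseteq X_0$ maximizing $|X|-3\dim(X)$; this set is non-empty.
    By Theorem~\ref{thm:packing}, the matroid on $X$ with rank function $\dim$ has three disjoint bases $S_0,T_0,Z$.
    Splitting $Z$ as in Section~\ref{sect:balancing}, we obtain disjoint balanced sets $S,T\subseteq X$
    such that $\chi(S)$ and $\chi(T)$ have the same span.

    Claim~\ref{claim:same} holds for these sets too.
    Indeed, for $E=(i,B)$ and $F=(j,C)$, the equality $S_E=S_F$ says that the linear form
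    \[
      v\mapsto\sum_{a\in B}v(i,a)-\sum_{a\in C}v(j,a)
    \]
    vanishes on $\chi(S)$, and $T_E=T_F$ says that it vanishes on $\chi(T)$.

  \subsection{Finding a common tuple (analogue of Section~\ref{sect:balanced})}
    Let $\instI$ have variables $1,\dotsc,n$, domains $A_i=\Sg(D_i)$,
    and two constraints with scope $(1,\dotsc,n)$ and relations $\Sg(S)$ and $\Sg(T)$.
    It is arc consistent.
    To prove Theorem~\ref{thm:width} it suffices to verify the last assumption of Theorem~\ref{thm:pq}.

    Fix paths $p,q$ from $i$ to $i$.
    We first follow them using only the generators, that is, with $S$ and $T$ in place of $\Sg(S)$ and $\Sg(T)$.
    A step through $S$ which ends at $j$ then takes an event $E$ to the event $(j,\proj_jS_E)$, and similarly for $T$.

    Let $a\in D_i$.
    Start at the event $(i,\{a\})$ and follow $p+q$ repeatedly.
    By Fact~\ref{fact:monotone} the weight never decreases, so it is eventually constant.
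    From then on, by Fact~\ref{fact:monotone} and Claim~\ref{claim:same}, all the visited events define the same subset of $S$.
    This subset determines an event at the coordinate $i$ uniquely.
    Hence there is a set $B\subseteq D_i$ such that, for all large $l$,
    both $l(p+q)$ and $l(p+q)+p$ take $(i,\{a\})$ to $(i,B)$.

    We show that $a\in B$ by turning the steps into random moves.
    In a step through $S$ from $j$ to $j'$, being at a value $b\in D_j$,
    choose $s\in S$ with $s_j=b$ with probability proportional to $w_S(s)$, and move to $s_{j'}$.
    Steps through $T$ are treated in the same way.
    Such a move carries the measure $b\mapsto\nu(j,\{b\})$ to the measure $b\mapsto\nu(j',\{b\})$.
    So $p+q$ defines a Markov chain on $D_i$ with a stationary distribution of full support, and all its states are recurrent.
    Thus $l(p+q)$ leads from $a$ to $a$ for infinitely many $l$, and $a\in B$.

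    Choose $l$ large enough for all $a\in D_i$ at once.
    The relation defined by $l(p+q)+p$ in $\instI$ is a subuniverse of $\algA^2$ and contains $(a,a)$ for every $a\in D_i$.
    It therefore contains $(a,a)$ for every $a\in A_i=\Sg(D_i)$.
    By Theorem~\ref{thm:pq} the instance $\instI$ has a solution, which is a tuple in $\Sg(S)\cap\Sg(T)$.
    This proves the bound on $r_\algA(n)$, and the bound on critical instances follows from Fact~\ref{fact:levi}.

\end{document}
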